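\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clly}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\bar{\varepsilon}}
\DeclareMathOperator{\rc}{rc}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\Widim}{Widim}
\DeclareMathOperator{\rank}{rank}

\title{The Phillips--Toms conjecture for $\ZZ^d$-actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the radius of comparison of the crossed product by a free minimal action of $\ZZ^d$ is half the mean dimension of the action. The new half of this equality is the lower bound. It holds for every action of a countably infinite amenable group with the uniform Rokhlin property, and is deduced from the recently established case of a single homeomorphism.
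\end{abstract}

\maketitle

{\bf Introduction.} The mean dimension of a dynamical system (\cite{lw}) and the radius of comparison of a $C^*$-algebra (\cite{toms}) both measure a rate of growth of dimension. Phillips and Toms conjectured (see the introduction to \cite{hp}) that
\[\rc(C(X)\rtimes G)=\tfrac12\mdim(X,G)\]
for every free minimal action of a countably infinite amenable group $G$ on a compact metrizable space $X$. Related conjectures are surveyed in \cite{gar}.

Giol and Kerr found in \cite{gk} the first minimal homeomorphisms whose crossed products have positive radius of comparison. Niu proved the inequality $\leq$ for actions with the uniform Rokhlin property and Cuntz comparison of open sets (\cite{n1}), and verified both conditions for all free minimal actions of $\ZZ^d$ (\cite{n2}). Hirshberg and Phillips (\cite{hp}) obtained lower bounds for all amenable groups, but in terms of a cohomological substitute for mean dimension. For $G=\ZZ$ the conjecture was proved in the September 2026 preprint \cite{oai}. For $G=\ZZ^d$ with $d\geq2$ it has, as far as we know, remained open, as has the question whether $\cZ$-stability of the crossed product forces the mean dimension to vanish.

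We settle both questions (Theorem \ref{main}). More generally, we prove the inequality $\geq$ for every amenable $G$ and every action with the uniform Rokhlin property, even when the crossed product is twisted by a $C(X,\TT)$-valued cocycle. We do not remove the Rokhlin hypothesis for general $G$, nor do we treat twists by non-trivial line bundles. The preprint \cite{oai} is used only through its main statement, and only in the proof of the last theorem.

Our argument loosely parallels Abadie's treatment of quantum Heisenberg manifolds (\cite[1.2, 2.2, 2.8]{ab}), which extends a theorem of Green (\cite[Situation 10]{rf}). There, a space lying over two dynamical systems yields an equivalence bimodule, one system is traded for the other, and traces change by a scale factor. We want to trade $G$ for $\ZZ$. An exact exchange is too much to ask, so we couple the two systems over an open set that misses a small proportion of each long orbit segment. The resulting bimodule is an equivalence only between ideals, but what it misses can be absorbed by a trivial bundle of small rank. In Section 1 we construct a minimal homeomorphism coupled in this way to the given action, with almost as much mean dimension. In Section 2 we carry comparison across the coupling.

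Several ingredients are borrowed. Matching Rokhlin towers of $G$ with towers of $\ZZ$ is the idea behind the orbit equivalence theorem of Ornstein and Weiss (\cite{ow1}). Minimality is obtained by inserting dense lists of words, as in \cite{lw} and \cite{gk}. Compression of regular representations to F\o lner sets is used in \cite{hp}, and the passage to tower subalgebras follows the pattern of \cite{ph}.

\section{Coupling an action of an amenable group to a minimal homeomorphism.}

Throughout, $G$ is a countably infinite amenable group acting on a non-empty compact metric space $(X,\rho)$, and $M_G(X)$ is the set of invariant Borel probability measures. A finite set $F\subset G$ is $(K,\eta)$-invariant if $|KF\setminus F|<\eta|F|$. A statement holds for \emph{sufficiently invariant} $F$ if it holds for all $(K,\eta)$-invariant $F$, for some finite $K\subset G$ and some $\eta>0$. Since $G$ is infinite, sufficiently invariant sets are as large as we please. By weak$^*$ compactness, if $C\subset X$ is closed and $\mu(C)<\delta$ for all $\mu\in M_G(X)$, then
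\begin{equation}\label{freq}
|\{g\in F: gx\in C\}|<\delta|F|
\end{equation}
for all sufficiently invariant $F$ and all $x\in X$.

Put $\rho_F(x,x')=\max_{g\in F}\rho(gx,gx')$. Let $\Widim_\delta(X,\rho_F)$ be the least dimension of a finite polyhedron that receives a continuous map from $X$ identifying only points at $\rho_F$-distance less than $\delta$. The quotient $\Widim_\delta(X,\rho_F)/|F|$ has the same finite limit $w_\delta$ along every F\o lner sequence, and $\mdim(X,G)=\sup_{\delta>0} w_\delta$ (\cite{lw}).

\begin{defi}[\cite{n1}]
The action has the \emph{uniform Rokhlin property} (URP) if, for all finite $K\subset G$ and $\delta>0$, there are finitely many open sets $V_\nu\subset X$ and $(K,\delta)$-invariant sets $\Gamma_\nu\subset G$ such that the sets $gV_\nu$, $g\in\Gamma_\nu$, are pairwise disjoint and $\mu(X\setminus\bigcup_\nu\Gamma_\nu V_\nu)<\delta$ for all $\mu\in M_G(X)$.
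\end{defi}

The formulation with closed bases and orbit capacity implies this one, by enlarging the bases slightly.

We say that a finite family $\cF$ of finite subsets of $G$ \emph{$\eta$-tiles} if every sufficiently invariant $F$ contains pairwise disjoint sets $Sc$, with $S\in\cF$ and $c\in G$, that cover at least $(1-\eta)|F|$ points. By the quasi-tiling theorem (\cite{ow2}), for all $K$ and $\eta$ there is a family of $(K,\eta)$-invariant sets that $\eta$-tiles.

\begin{prop}\label{equal}
For all finite $K\subset G$ and $0<\eta<1$ there is a family of $(K,\eta)$-invariant sets that $\eta$-tiles, whose members contain $e$ and all have the same cardinality.
\end{prop}

\begin{proof}
Let $\alpha=\eta/4$. Take a family $\cP$ of $(K,\alpha)$-invariant sets that $\alpha$-tiles, let $M$ be the largest cardinality of its members, and fix an integer $\ell\geq M/\alpha$. Take a second family that $\alpha$-tiles, whose members $Q$ have at least $\ell/\alpha$ points and are covered, up to a proportion $\alpha$, by disjoint translates of members of $\cP$.

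Run through the tiles of each $Q$ and collect them into groups, closing a group as soon as it has $\ell$ or more points. Discard the unfinished group, and remove fewer than $M$ points from each of the others so as to leave exactly $\ell$. Each resulting set $S$ satisfies $|KS\setminus S|\leq\alpha(\ell+M)+M\leq3\alpha\ell$. Together these sets cover at least
\[\big((1-\alpha)|Q|-\ell\big)\frac{\ell}{\ell+M}\geq(1-3\alpha)|Q|\]
points of $Q$. Translated on the right so as to contain $e$, they form the required family.
\end{proof}

The tiles met along an orbit segment change with the base point. The next result assigns most of them, continuously, to a fixed set of places.

\begin{prop}\label{match}
Assume the URP. Let $\cF$ be a family that $\eta$-tiles, whose members contain $e$ and have cardinality $\ell$. There are continuous functions $\varphi_S:X\to[0,1]$, $S\in\cF$, with the following properties, where $U_S=\{\varphi_S>0\}$.
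\begin{enumerate}
\item The sets $gU_S$, for $S\in\cF$ and $g\in S$, are pairwise disjoint, and their union has measure at least $1-2\eta$ for every $\mu\in M_G(X)$.
\item For every sufficiently invariant $F$ there is a matrix $(\theta_{i,(S,c)})$ of continuous functions $X\to[0,1]$, with at most $|F|/\ell$ rows, and with columns indexed by the pairs $(S,c)$ such that $Sc\subset F$. At every $x\in X$:
\begin{itemize}
\item each row and each column has at most one non-zero entry;
\item $\theta_{i,(S,c)}(x)>0$ implies $\varphi_S(cx)>1/2$;
\item at least $(1-5\eta)|F|/\ell$ entries equal $1$.
\end{itemize}
\end{enumerate}
\end{prop}

Notice that, by (1), for each $x$ the tiles $Sc$ with $cx\in U_S$ are pairwise disjoint.

\begin{proof}
Let $E=\bigcup_{S\in\cF}S$, and for $P\subset G$ put $P^\circ=\{g\in P:EE^{-1}g\subset P\}$. Choose a family $\cP$ that $\eta$-tiles, with members so invariant that $|P^\circ|\geq(1-\eta)|P|$. Let $M=\max_{P\in\cP}|P|$ and $\delta=\eta/M$.

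Take towers $(V_\nu,\Gamma_\nu)$ given by the URP, with remainder of measure less than $\delta$. We may assume that each $\Gamma_\nu$ contains disjoint tiles $Sc$, $S\in\cF$, covering at least $(1-\eta)|\Gamma_\nu|$ points; fix such tiles. Exhaust each $V_\nu$ by open sets whose closures lie in $V_\nu$. The measure of a closed set is an upper semicontinuous function on the compact space $M_G(X)$. Hence at some stage $V'_\nu$ of the exhaustion the closed set $R=X\setminus\bigcup_\nu\Gamma_\nu V'_\nu$ satisfies $\mu(R)<\delta$ for all $\mu\in M_G(X)$.

Let $h_\nu:X\to[0,1]$ be continuous, equal to $1$ on $V_\nu'$ and to $0$ outside $V_\nu$. Set
\[\varphi_S(x)=\sum h_\nu(c^{-1}x),\]
the sum being over the pairs $(\nu,c)$ for which $Sc$ is one of the tiles of shape $S$ chosen in $\Gamma_\nu$. The disjointness in (1) follows from that of the levels of the towers. Let $V$ be the union of the open sets $ScV'_\nu$ over all chosen tiles. Then $\mu(V)\geq(1-\eta)(1-\delta)>1-2\eta$, which completes the proof of (1). Notice also that $0<\varphi_S(x)<1$ implies $x\in R$.

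Let $F$ be sufficiently invariant. It contains disjoint translates of members of $\cP$, which we call cells, covering at least $(1-\eta)|F|$ points. By (\ref{freq}), for each $x$ there are at most $\delta|F|$ elements $g\in F$ with $gx\in R$, and at most $2\eta|F|$ with $gx\notin V$.

For a cell $P$, order the pairs $(S,c)$ with $Sc\subset P$, and put
\[\beta_P(x)=\min_{Sc\subset P}|2\varphi_S(cx)-1|,\qquad \Sigma_P(x)=\{(S,c):Sc\subset P,\ \varphi_S(cx)>1/2\}.\]
The tiles in $\Sigma_P(x)$ are disjoint, so there are at most $\lfloor|P|/\ell\rfloor$ of them. Allot that many rows to $P$. In the $i$-th of these rows, put $\beta_P(x)$ in the column of the $i$-th element of $\Sigma_P(x)$, if there is one, and put $0$ elsewhere. The entries are continuous, because $\Sigma_P$ is locally constant where $\beta_P>0$.

It remains to count the entries equal to $1$. A cell with $\beta_P(x)<1$ contains some $c$ with $cx\in R$, so such cells cover at most $M\delta|F|=\eta|F|$ points. Therefore at least $(1-5\eta)|F|$ elements $g$ satisfy $gx\in V$ and lie in $P^\circ$ for a cell $P$ with $\beta_P(x)=1$. Such a $g$ belongs to a tile $Sc$ with $\varphi_S(cx)=1$, and $Sc\subset EE^{-1}g\subset P$. The column of this tile contains a $1$. Since tiles have $\ell$ points, (2) follows.
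\end{proof}

From now on we assume the URP. Fix numbers $\eps_n>0$, $n\geq0$, write $\be_n=\sum_{i\geq n}\eps_i$, and suppose that $\be_0<1$. Put $\eta_n=\eps_n/6$, and let $K_n$ be finite sets increasing to $G$.

We define recursively families $\cF_n$ that $\eta_n$-tile, whose members contain $e$ and have a common cardinality $\ell_n$, starting with $\cF_0=\{\{e\}\}$. Let
\[Y_n=(X\times\cF_n\times[0,1])/(X\times\cF_n\times\{0\})\]
be the cone over $X\times\cF_n$, with vertex $*$ and a compatible metric, and put
\[C_n=\{*\}\cup(X\times\cF_n\times\{1\}).\]
We also define continuous maps $\lambda_0,\dots,\lambda_{k_n-1}:Y_{n+1}\to Y_n$, whose values at $y$ are called the \emph{children} of $y$. Set $L_0=1$ and $L_{n+1}=k_nL_n$. By iteration, a point $y\in Y_N$ has \emph{descendants} $\lambda^{N,n}_j(y)\in Y_n$, $0\leq j<L_N/L_n$, for every $n\leq N$. We list them in lexicographic order.

Suppose that $\cF_n$ and the maps at lower levels have been defined. Fix $S_n\in\cF_n$, and let $\varphi^n_S$ and $U^n_S$ be given by Proposition \ref{match} for $\cF_n$ and $\eta_n$. Call two points of $Y_n$ \emph{near} if their corresponding descendants at all levels $\leq n$ are at distance less than $2^{-n}$. By compactness there is a list $y_0,\dots,y_{m-1}\in Y_n$, with $m=m_n\geq2$, such that every pair of points of $Y_n$ is near some pair $(y_i,y_{i+1})$.

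By Proposition \ref{equal} we can now choose $\cF_{n+1}$ so that its members are $(K_{n+1},\frac1{n+1})$-invariant, are invariant enough for Proposition \ref{match}(2), and are so large that
\[q:=\lceil\ell_{n+1}/\ell_n\rceil\geq(m+3)/\eta_n.\]
For $F\in\cF_{n+1}$ let $\theta^F$ be the matrix of that proposition, completed with zero rows so that its rows are numbered $1,\dots,q$. Put $k_n=m+1+q$ and $\kappa_i(t)=\min(1,\max(0,qt-i+1))$. Define
\begin{align*}
\lambda_i(x,F,t)&=y_i &&(0\leq i<m),\\
\lambda_m(x,F,t)&=(x,S_n,t),\\
\lambda_{m+i}(x,F,t)&=\big(cx,\ S,\ \kappa_i(t)\min(1,2\theta^F_{i,(S,c)}(x))\big) &&(1\leq i\leq q).
\end{align*}
In the last line $(S,c)$ is the column of the non-zero entry in row $i$ of $\theta^F(x)$; if that row vanishes, the value is $*$. The height of $\lambda_{m+i}$ in the cone is continuous and vanishes at $t=0$, and $(S,c)$ is locally constant where the height is positive. So all these maps are well defined and continuous.

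\begin{prop}\label{coupling}
The following statements hold for every $n$.
\begin{enumerate}
\item $\ell_{n+1}\leq k_n\ell_n$. In particular $\ell_n\leq L_n$.
\item Each point of $Y_{n+1}$ has at most $\eps_nk_n$ children outside $C_n$.
\item Let $N>n$, $F\in\cF_N$ and $J=L_N/L_n$. There are open sets $W_{j,g}\subset X$, for $0\leq j<J$ and $g\in F$, such that every point of $X$ lies in at least $(1-\be_n)J$ of them, and two distinct sets that share an index $j$ or an index $g$ are disjoint. For $x\in W_{j,g}$,
\[\lambda_j^{N,n}(x,F,1)=(gx,S,1),\]
where $S\in\cF_n$ satisfies $\varphi^n_S(gx)>1/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) holds because $k_n\geq q$. At least $(1-5\eta_n)(q-1)$ rows of $\theta^F(x)$ contain a $1$. So all but at most $m+2+5\eta_nq$ of the children of $(x,F,t)$ come from such rows. A child of this kind lies in $C_n$ unless $0<\kappa_i(t)<1$, which happens for at most one $i$. Since $m+3+5\eta_nq\leq6\eta_nq\leq\eps_nk_n$, we obtain (2).

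Say that the child $\lambda_{m+i}(x,F,1)$ is \emph{matched}, with center $c$, if $\theta^F_{i,(S,c)}(x)>1/2$ for some $S$. This is an open condition on $x$, and the child is then $(cx,S,1)$, with $\varphi_S^n(cx)>1/2$. By the count above, at least $(1-\eps_n)k_n$ children are matched. Their tiles $Sc$ are disjoint subsets of $F$.

Let $W_{j,g}$ be the set of $x$ for which $\lambda^{N,n}_j(x,F,1)$ is reached through a chain of matched children, with successive centers $c_{N-1},\dots,c_n$ such that $g=c_n\cdots c_{N-1}$. This set is open, and the formula in (3) holds on it. For fixed $x$, the index $j$ determines $g$. By induction on $N-n$, different indices $j$ give disjoint tiles $Sg\subset F$, hence different elements $g$. Finally, the number of matched chains is at least $J\prod_{n\leq i<N}(1-\eps_i)\geq(1-\be_n)J$.
\end{proof}

\begin{nota}
Let $\Omega_n$ be the compact space of pairs $(o,\xi)\in\ZZ/L_n\times Y_n^{\ZZ}$ such that $\xi$ is constant on each interval of length $L_n$ beginning at an integer congruent to $-o$. We call these the \emph{$n$-intervals}. Put $T(o,\xi)=(o+1,\xi(\cdot+1))$. An equivariant map $\Omega_{n+1}\to\Omega_n$ is obtained by reducing $o$ modulo $L_n$, and replacing the value $y$ on an $(n+1)$-interval by the values $\lambda_0(y),\dots,\lambda_{k_n-1}(y)$ on its successive $n$-intervals. We denote the inverse limit by $(\Omega,T)$, and its points by $\omega=(o_n,\xi_n)_{n\geq0}$.
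\end{nota}

\begin{prop}\label{mdim}
The space $\Omega$ is infinite, compact and metrizable, and $T$ is minimal. Let $\delta>0$, and let $f:X\to[0,1]^D$ be a continuous map that identifies only points at distance less than $\delta$. Then
\[\mdim(\Omega,T)\geq(1-\be_0)w_\delta-(D+1)\be_0.\]
\end{prop}

\begin{proof}
The space $\Omega$ is non-empty by compactness, and it maps onto the infinite odometer $\varprojlim\ZZ/L_n$. Let $\omega,\omega'\in\Omega$. The integers $j$ with $|j|\leq L_n/2$ lie in two consecutive $n$-intervals of $\omega'$. Every $(n+1)$-interval of $\omega$ begins with the list $y_0,\dots,y_{m_n-1}$. So some translate of $\omega$ has the same $n$-intervals as $\omega'$, and carries on these two intervals values near those of $\omega'$. These translates converge to $\omega'$ as $n\to\infty$, which proves minimality.

Fix $N\geq1$ and put $F=S_N$. Let $I_N=[0,L_N)$, and for $n\geq N$ let $I_{n+1}$ be the interval of length $L_{n+1}$ in which $I_n$ occupies the place of the child $\lambda_{m_n}$. Since $0<m_n<k_n-1$, these intervals exhaust $\ZZ$. Giving $I_n$ the value $(x,S_n,1)$ for all $n\geq N$ determines a point $\omega(x)\in\Omega$ that depends continuously on $x$. At this point $\xi_0(j)=\lambda^{N,0}_j(x,F,1)$ for $0\leq j<L_N$.

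Let $\rho'$ be a metric on $\Omega$. By uniform continuity there is $\delta'>0$, independent of $N$, with the following property: if two points of $\Omega$ are at distance less than $\delta'$, and their coordinates $\xi_0(0)$ are $(x,\{e\},1)$ and $(x',\{e\},1)$, then $\rho(x,x')<\delta$. Let $\pi:\Omega\to P$ be a map to a polyhedron that realizes $\Widim_{\delta'}(\Omega,\rho'_{I_N})$.

Take the sets $W_{j,g}$ of Proposition \ref{coupling}(3), with $n=0$. By compactness there are continuous functions $\chi_{j,g}:X\to[0,1]$, vanishing outside $W_{j,g}$, at least $(1-\be_0)L_N$ of which equal $1$ at each point. Put $\psi_g=1-\sum_j\chi_{j,g}$, and consider the map
\[\Phi(x)=\Big(\pi(\omega(x)),\ (\chi_{j,g}(x))_{j,g},\ (\psi_g(x)f(gx))_{g\in F}\Big).\]
At each point at most $L_N$ of the $\chi_{j,g}$ are non-zero, so at most $\be_0L_N$ of them take a value in $(0,1)$. Since $|F|=\ell_N\leq L_N$, at most $\be_0L_N$ of the $\psi_g$ are non-zero. Thus $\Phi$ takes values in a polyhedron of dimension at most $\dim P+(D+1)\be_0L_N$.

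Suppose that $\Phi(x)=\Phi(x')$, and let $g\in F$. Then $\psi_g(x)=\psi_g(x')$. If this number is positive, $f(gx)=f(gx')$. If it is zero, $x$ and $x'$ lie in the same $W_{j,g}$, so the coordinates $\xi_0(0)$ of $T^j\omega(x)$ and $T^j\omega(x')$ are $(gx,\{e\},1)$ and $(gx',\{e\},1)$. In both cases $\rho(gx,gx')<\delta$. Consequently
\[\Widim_\delta(X,\rho_{S_N})\leq\Widim_{\delta'}(\Omega,\rho'_{I_N})+(D+1)\be_0L_N.\]
Now $(S_N)$ is a F\o lner sequence, and $\ell_N\geq(1-\be_0)L_N$ by Proposition \ref{coupling}(3). Divide by $L_N$ and let $N\to\infty$.
\end{proof}

\section{The radius of comparison of crossed products by amenable groups}

For positive matrices $a,b$ over a unital $C^*$-algebra $A$, we write $a\precsim b$ if $w_i^*bw_i\to a$ for some matrices $w_i$ over $A$, and $a\sim b$ if $a\precsim b\precsim a$. The identity matrix of size $t$ is $1_t$. For a tracial state $\tau$ put $d_\tau(a)=\lim_i(\tau\otimes\mathrm{Tr})(a^{1/i})$. The algebra has \emph{$r$-comparison} if $a\precsim b$ whenever $d_\tau(a)+r<d_\tau(b)$ for all $\tau$, and $\rc(A)$ is the infimum of such $r\geq0$. All our algebras are nuclear, so quasitraces need not be considered.

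\begin{rk}\label{cuntz}
We use the following standard facts (see \cite[Section 1]{ph}). One has $a\precsim b$ if and only if $(a-\eps)_+\precsim b$ for all $\eps>0$. If $\|a-b\|<\eps$ and $t\geq0$, then $(a-\eps-t)_+\precsim(b-t)_+$. Besides, $(a+b-\eps)_+\precsim(a-\eps)_+\oplus b$. For a projection $q$, the decomposition $a=a^{1/2}qa^{1/2}+a^{1/2}(1-q)a^{1/2}$ gives
\begin{equation}\label{cut}
(qaq-\eps)_+\precsim(a-\eps)_+\precsim(qaq-\eps)_+\oplus(1-q).
\end{equation}
The crossed product by a minimal homeomorphism of an infinite compact metrizable space has stable rank one (\cite{al}). In an algebra of stable rank one, $a\oplus p\precsim b\oplus p$ implies $a\precsim b$ when $p$ is a projection (\cite[Section 4]{rw}).
\end{rk}

The disjoint union $W$ of the sets $W_{j,g}$ in Proposition \ref{coupling} is an open subset both of $X\times\{0,\dots,J-1\}$ and of $X\times F$. Thus $C_0(W)$ is an equivalence bimodule between an ideal on the side of $\ZZ$ and an ideal on the side of $G$. The next result moves positive elements across such a bimodule and bounds the cost of what lies outside the ideal. The bound does not involve the dimension of the base space.

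\begin{prop}\label{exchange}
Let $Y$ be a compact metrizable space and $h\geq0$ an integer.
\begin{enumerate}
\item If $\psi_1,\dots,\psi_J\in C(Y)_+$, and at most $h$ of them are non-zero at each point, then $\bigoplus_j\psi_j\precsim1_h$.
\item Let $(a_j)$ and $(b_g)$ be finite families in $M_s(C(Y))_+$. Let $W_{j,g}\subset Y$ be open sets, pairwise disjoint for each fixed $g$, such that $a_j\leq2b_g$ on $W_{j,g}$. Suppose that for each $y$ there are at most $h$ indices $j$ with $a_j(y)\neq0$ and $y\notin\bigcup_gW_{j,g}$. Then
\[\bigoplus_ja_j\precsim\Big(\bigoplus_gb_g\Big)\oplus1_{sh}.\]
\end{enumerate}
\end{prop}

\begin{proof}
For (1) we may assume $0<h<J$. Let $V$ be a scalar $h\times J$ matrix any $h$ columns of which are linearly independent, for instance a Vandermonde matrix. There is $\gamma>0$ such that $\|V\zeta\|^2\geq\gamma\|\zeta\|^2$ for all vectors $\zeta$ with at most $h$ non-zero coordinates. For $\Psi=\bigoplus_j\psi_j$ this gives
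\[\gamma\Psi\leq\Psi^{1/2}V^*V\Psi^{1/2}\sim V\Psi V^*\precsim1_h.\]

For (2), fix $\eps>0$ and put $E_j=\{y:\|a_j(y)\|\geq\eps\}$. Any $h+1$ of the closed sets $E_j\setminus\bigcup_gW_{j,g}$ have empty intersection, so they have open neighborhoods $O_j$ with the same property. Choose continuous functions $\psi_j,\chi_{j,g}\geq0$, vanishing outside $O_j$ and $W_{j,g}$ respectively, such that $\psi_j+\sum_g\chi_{j,g}$ is at most $1$, and equals $1$ on $E_j$. Then
\[(a_j-\eps)_+\precsim\Big(\psi_j+\sum_g\chi_{j,g}\Big)a_j\precsim\psi_j1_s\oplus\bigoplus_g\chi_{j,g}a_j.\]
For fixed $g$ the elements $\chi_{j,g}a_j$ are mutually orthogonal, and their sum is at most $2b_g$. Take the direct sum over $j$ and apply (1) to the $\psi_j$. Since $\eps$ is arbitrary, (2) follows.
\end{proof}

\begin{nota}\label{algebras}
Let $\sigma:G\times G\to C(X,\TT)$ be a normalized $2$-cocycle. The algebra $A=C(X)\rtimes_\sigma G$ is generated by $C(X)$ and unitaries $v_g$ with $v_gfv_g^*=f\circ g^{-1}$ and $v_gv_h=\sigma(g,h)v_{gh}$. For $x\in X$ it is represented on $\ell^2(G)$ by
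\[\pi_x(f)\delta_h=f(hx)\delta_h,\qquad\pi_x(v_g)\delta_h=\sigma(g,h)(ghx)\,\delta_{gh}.\]

Let $B=C(\Omega)\rtimes_T\ZZ$. It is the inductive limit of the algebras $B_n=C(\Omega_n)\rtimes_T\ZZ$, and we use the same name for an element and for its images. Let $u$ be the unitary with $ufu^*=f\circ T^{-1}$. For $a\in C(Y_n)$, let $\iota_n(a)\in C(\Omega_n)$ be the function equal to $a(\xi(0))$ where $o=0$, and to $0$ elsewhere. We extend $\iota_n$ to matrices entrywise.

The elements $u^i\iota_n(a)u^{-j}$, $0\leq i,j<L_n$, span a copy $D_n\subset B_n$ of $M_{L_n}(C(Y_n))$. A positive element of $M_R(D_n)$, viewed as a matrix $a$ of size $RL_n$ over $C(Y_n)$, satisfies $a\sim\iota_n(a)$ in $B_n$. For a positive matrix $a$ over $C(Y_n)$ and $N>n$, put $a^{[N]}=\bigoplus_ja\circ\lambda^{N,n}_j$. Since $\iota_n(a)=\sum_ju^{jL_n}\iota_N(a\circ\lambda_j^{N,n})u^{-jL_n}$, with orthogonal summands, we have
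\begin{equation}\label{push}
\iota_n(a)\sim\iota_N(a^{[N]}).
\end{equation}
\end{nota}

\begin{prop}\label{level}
Suppose that $A$ has $r$-comparison. Let $a,b\in M_s(C(Y_n))_+$ satisfy
\[(1-\eps_n)\big(\rank b(y)-\rank a(y)\big)>rL_n\quad\text{for all }y\in Y_n.\]
Then for every $\eps>0$ there are $M>n$ and an integer $t\leq4\be_nsL_M/L_n$ such that
\[\iota_n((a-\eps)_+)\precsim\iota_n(b)\oplus\iota_M(1_t)\quad\text{in }B.\]
\end{prop}

\begin{proof}
Define elements of $M_s(C(X))_+$ by
\[\hat a(x)=\sum_{S\in\cF_n}\varphi^n_S(x)\,a(x,S,1),\qquad\hat b(x)=\sum_{S\in\cF_n}\varphi^n_S(x)\,b(x,S,1).\]
At each point at most one summand is non-zero. A tracial state $\tau$ on $A$ restricts to a measure $\mu\in M_G(X)$. By Propositions \ref{match}(1) and \ref{coupling}(1),
\[\sum_S\mu(U_S^n)\geq(1-2\eta_n)/\ell_n\geq(1-\eps_n)/L_n.\]
The hypothesis therefore gives $d_\tau(\hat b)-d_\tau(\hat a)>r$. So $\hat a\precsim\hat b$ in $A$.

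Choose a finite set $K\subset G$ containing $e$, and $w=\sum_{g\in K}w_gv_g$ with $w_g\in M_s(C(X))$, such that $\|w^*\hat bw-\hat a\|<\eps/4$. For finite $F\subset G$, the operator $\pi_x(w)$ maps $\ell^2(F)^s$ into $\ell^2(KF)^s$, by a matrix that depends continuously on $x$. Compressing $\pi_x(w^*\hat bw-\hat a)$ to $\ell^2(F)^s$, we obtain
\begin{equation}\label{folner}
\bigoplus_{g\in F}(\hat a-\eps/4)_+\circ g\ \precsim\ \bigoplus_{g\in KF}\hat b\circ g\quad\text{over }C(X).
\end{equation}

Let $E=\bigcup_{S\in\cF_n}S$, and choose $N>n$ such that $|EKF|\leq(1+\be_n)|F|$ for all $F\in\cF_N$. Put $J=L_N/L_n$ and $a'=(a-\eps/2)_+$. Fix $F\in\cF_N$, take the sets $W_{j,g}$ of Proposition \ref{coupling}(3), and write $\lambda_j^F(x)=\lambda^{N,n}_j(x,F,1)$. On $W_{j,g}$ we have $\lambda^F_j(x)=(gx,S,1)$ with $1/2<\varphi^n_S(gx)\leq1$. Hence, on that set,
\[a'\circ\lambda_j^F\leq2(\hat a-\eps/4)_+\circ g,\qquad\hat b\circ g\leq b\circ\lambda^F_j.\]

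Say that $j$ and $g$ are matched at $x$ if $x\in W_{j,g}$. At each $x$, at most $\be_nJ$ indices $j$ are unmatched. The elements $g\in KF$ with $gx\in U^n_S$ for some $S$ give disjoint tiles $Sg\subset EKF$. Their number is therefore at most $(1+\be_n)\ell_N/\ell_n\leq(1+\be_n)J$, and at least $(1-\be_n)J$ of them are matched. So at most $2\be_nJ$ unmatched elements $g\in KF$ have $\hat b(gx)\neq0$.

Now apply Proposition \ref{exchange}(2), then (\ref{folner}), and then Proposition \ref{exchange}(2) with the roles of $j$ and $g$ interchanged. With $t_0=s\lfloor3\be_nJ\rfloor$, the result is
\[\bigoplus_ja'\circ\lambda_j^F\precsim\Big(\bigoplus_jb\circ\lambda_j^F\Big)\oplus1_{t_0}.\]
In other words, $a'^{[N]}\precsim b^{[N]}\oplus1_{t_0}$ over $X\times\cF_N\times\{1\}$. The same relation holds at the vertex, by comparing ranks. Hence it holds over $C_N$.

By the Tietze theorem there are a matrix $z$ over $C(Y_N)$ and an open set $O\supset C_N$ such that
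\[\|z^*(b^{[N]}\oplus1_{t_0})z-a'^{[N]}\|<\eps/2\quad\text{at every point of }O.\]
Let $\psi:Y_N\to[0,1]$ be continuous, equal to $0$ on $C_N$ and to $1$ outside $O$. Then $((1-\psi)a'^{[N]}-\eps/2)_+\precsim b^{[N]}\oplus1_{t_0}$, and so, by Remark \ref{cuntz},
\[((a-\eps)_+)^{[N]}=(a'^{[N]}-\eps/2)_+\precsim b^{[N]}\oplus1_{t_0}\oplus\psi1_{sJ}\quad\text{over }C(Y_N).\]
Finally, pass to level $M=N+1$. By Propositions \ref{coupling}(2) and \ref{exchange}(1), $\psi^{[M]}\precsim1_{\lfloor\eps_Nk_N\rfloor}$. In view of (\ref{push}), the statement holds with
\[t=k_Nt_0+sJ\lfloor\eps_Nk_N\rfloor\leq4\be_nsJk_N=4\be_nsL_M/L_n.\qedhere\]
\end{proof}

\begin{prop}\label{rc}
With Notation \ref{algebras}, $\rc(B)\leq\rc(A)$.
\end{prop}

\begin{proof}
Suppose that $A$ has $r$-comparison, and let $r'>r$. Let $a,b\in M_R(B)_+$ satisfy $d_\tau(a)+r'<d_\tau(b)$ for all tracial states $\tau$ on $B$. Given $\eps>0$, we show that $(a-2\eps)_+\precsim b$. We write $\tau$ also for $\tau\otimes\mathrm{Tr}$.

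Put $f(t)=\min(1,t/\eps)$ and $f_\delta(t)=\min(1,(t-\delta)_+/\delta)$. Then $\tau(f(a))\leq d_\tau(a)$, and $\tau(f_\delta(b))$ increases to $d_\tau(b)$ as $\delta$ decreases to $0$. By compactness of the trace space there is $\delta>0$ such that
\begin{equation}\label{gap}
\tau(f(a))+r'<\tau(f_\delta(b))\quad\text{for all }\tau.
\end{equation}

Call an element of $B_m$ \emph{local} if it is a finite sum $\sum_j\phi_ju^j$, where each $\phi_j$ depends only on $o$ and on finitely many coordinates of $\xi$. Local elements form a dense $*$-subalgebra of $B_m$. For some $m$ we can therefore find positive $R\times R$ matrices $a_0,b_0$ of local elements of $B_m$, such that $\|a-a_0\|<\eps$ and $\|b-b_0\|<\delta$ in $B$, and such that (\ref{gap}) holds for $a_0,b_0$. The last inequality then holds for all tracial states on $B_n$ when $n$ is large. Otherwise a weak$^*$ limit of offending traces would give a tracial state on $B$ that violates it. Thus, for large $n$ and all tracial states $\tau$ on $B_n$,
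\begin{equation}\label{gapn}
d_\tau((a_0-\eps)_+)+r'<d_\tau((b_0-\delta)_+).
\end{equation}

Choose $p$ such that $a_0$ and $b_0$ involve only powers $u^j$ and coordinates $\xi(j)$ with $|j|\leq p$. Let $q\in M_R(B_n)$ be the characteristic function of $\{p\leq o<L_n-p\}$ times $1_R$. On that set the window $[-p,p]$ lies in a single $n$-interval. Hence $qa_0q$ and $qb_0q$ belong to $M_R(D_n)$. Besides, $1-q\sim\iota_n(1_{2pR})$. Regard
\[a_n=(qa_0q-\eps)_+\quad\text{and}\quad b_n=(qb_0q-\delta)_+\]
as matrices of size $RL_n$ over $C(Y_n)$. By Remark \ref{cuntz},
\begin{equation}\label{ends}
(a-2\eps)_+\precsim\iota_n(a_n\oplus1_{2pR})\quad\text{and}\quad\iota_n(b_n)\precsim b\quad\text{in }B.
\end{equation}
For $y\in Y_n$, the constant sequence $y$ determines a periodic orbit in $\Omega_n$. The corresponding tracial state $\tau_y$ on $B_n$ satisfies $d_{\tau_y}(\iota_n(c))=\rank c(y)/L_n$ for all positive matrices $c$ over $C(Y_n)$. So (\ref{cut}) and (\ref{gapn}) yield
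\[\rank b_n(y)-\rank a_n(y)>r'L_n-2pR\quad\text{for all }y\in Y_n.\]

Put $\kappa=(r'-r)/2$, $h=\lfloor\kappa L_n\rfloor$ and $\tilde a=a_n\oplus1_{2pR}\oplus1_h$. The matrix $\tilde a$ has size $s\leq(R+\kappa)L_n+2pR$, and $\rank b_n-\rank\tilde a>(r+\kappa)L_n-4pR$ everywhere. The numbers $p$, $R$ and $\kappa$ do not depend on $n$, while $\be_n\to0$ and $L_n\to\infty$. We may thus fix $n$ so large that $4\be_ns\leq h$ and that the pair $\tilde a,b_n$ satisfies the hypothesis of Proposition \ref{level}.

For $0<\eps'<1$ that proposition gives $M$ and $t\leq hL_M/L_n$ such that
\begin{align*}
\iota_n\big((a_n-\eps')_+\oplus1_{2pR}\big)\oplus\iota_n(1_h)&\precsim\iota_n(b_n)\oplus\iota_M(1_t)\\
&\precsim\iota_n(b_n)\oplus\iota_n(1_h),
\end{align*}
the second step being a consequence of (\ref{push}). Since $T$ is minimal, Remark \ref{cuntz} allows us to cancel the projection $\iota_n(1_h)$. Letting $\eps'\to0$, we get $\iota_n(a_n\oplus1_{2pR})\precsim\iota_n(b_n)$. Together with (\ref{ends}), this shows that $(a-2\eps)_+\precsim b$.
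\end{proof}

\begin{clly}\label{transfer}
Suppose that the action of $G$ on $X$ has the URP, and let $w<\mdim(X,G)$. There is a minimal homeomorphism $T$ of an infinite compact metrizable space $\Omega$ such that $\mdim(\Omega,T)>w$ and, for every cocycle $\sigma$,
\[\rc(C(\Omega)\rtimes_T\ZZ)\leq\rc(C(X)\rtimes_\sigma G).\]
\end{clly}

\begin{proof}
Choose $\delta$ with $w_\delta>w$, and then a map $f:X\to[0,1]^D$ as in Proposition \ref{mdim}; one exists because $X$ is compact. Now choose the numbers $\eps_n$ so small that $(1-\be_0)w_\delta-(D+1)\be_0>w$, and apply Propositions \ref{mdim} and \ref{rc}.
\end{proof}

\begin{rk}\label{known}
The following results of other authors are needed for the final statement.
\begin{enumerate}
\item[(a)] For every minimal homeomorphism $T$ of an infinite compact metrizable space $\Omega$, one has $\rc(C(\Omega)\rtimes_T\ZZ)=\frac12\mdim(\Omega,T)$, the value $\infty$ included (\cite{oai}).
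\item[(b)] Suppose that a free minimal action has the URP and Cuntz comparison of open sets (COS), in the sense of \cite{n1}. Then $\rc(C(X)\rtimes G)\leq\frac12\mdim(X,G)$ (\cite{n1}), and $C(X)\rtimes G$ is $\cZ$-stable if $\mdim(X,G)=0$ (\cite{n3}).
\item[(c)] The URP and COS hold for all free minimal actions of $\ZZ^d$ (\cite{n2}). They also hold for minimal extensions of free actions on the Cantor set of finitely generated groups of subexponential growth (\cite{n1}).
\item[(d)] Free actions of amenable groups with the small boundary property have the URP (\cite[Section 3]{ks}).
\item[(e)] An infinite-dimensional simple separable unital nuclear $C^*$-algebra is $\cZ$-stable if and only if it has finite nuclear dimension (\cite{wi}, \cite{cetww}). In that case it has strict comparison (\cite{ro}), so its radius of comparison is $0$.
\end{enumerate}
\end{rk}

\begin{thm}\label{main}
Let a countably infinite amenable group $G$ act on a compact metrizable space $X$ with the uniform Rokhlin property. Then, for every normalized $2$-cocycle $\sigma:G\times G\to C(X,\TT)$,
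\[\rc(C(X)\rtimes_\sigma G)\geq\tfrac12\mdim(X,G).\]
In particular:
\begin{enumerate}
\item For every $d\geq1$ and every free minimal action of $\ZZ^d$ on a compact metrizable space $X$,
\[\rc(C(X)\rtimes\ZZ^d)=\tfrac12\mdim(X,\ZZ^d).\]
Moreover, the vanishing of the mean dimension is equivalent to each of the following properties of the crossed product: $\cZ$-stability, finite nuclear dimension, and strict comparison.
\item The conclusions of (1) hold for every free minimal action of $G$ with the URP and COS. This includes the minimal extensions of free Cantor actions of finitely generated groups of subexponential growth.
\item For arbitrary $G$, the inequality holds for every extension of a free action with the small boundary property. If such an extension is minimal and has positive mean dimension, then none of the algebras $C(X)\rtimes_\sigma G$ is $\cZ$-stable.
\end{enumerate}
\end{thm}

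\begin{proof}
Let $w<\mdim(X,G)$, and take $(\Omega,T)$ as in Corollary \ref{transfer}. By Remark \ref{known}(a),
\[\rc(C(X)\rtimes_\sigma G)\geq\rc(C(\Omega)\rtimes_T\ZZ)=\tfrac12\mdim(\Omega,T)>\tfrac12w.\]
Letting $w$ increase to $\mdim(X,G)$ proves the inequality, whether the mean dimension is finite or not.

For a free minimal action with the URP and COS, the opposite inequality is given by Remark \ref{known}(b). By the same remark, zero mean dimension implies $\cZ$-stability. By Remark \ref{known}(e), $\cZ$-stability is equivalent to finite nuclear dimension and implies strict comparison. Strict comparison makes the radius of comparison vanish, and then the mean dimension vanishes by the inequality just proved. In view of Remark \ref{known}(c), this proves (1) and (2).

Finally, the URP passes to extensions, because towers pull back and invariant measures push forward. So the first assertion of (3) follows from Remark \ref{known}(d). A minimal extension of a free action is free and minimal, so its twisted crossed products are simple. The second assertion then follows from Remark \ref{known}(e).
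\end{proof}

\end{document}
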